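\documentclass[a4paper,10pt]{article}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\T}{\mathbf T}
\newcommand{\R}{\mathbf R}
\newcommand{\aA}{\mathcal A}
\newcommand{\bB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\dD}{\mathcal D}
\newcommand{\eE}{\mathcal E}
\newcommand{\gG}{\mathcal G}
\newcommand{\iI}{\mathcal I}
\newcommand{\mM}{\mathcal M}
\newcommand{\nN}{\mathcal N}
\newcommand{\pP}{\mathcal P}
\newcommand{\rR}{\mathcal R}
\newcommand{\tT}{\mathcal T}
\newcommand{\xX}{\mathcal X}
\newcommand{\mart}{\mathfrak m}
\newcommand{\md}{\mathrm d}
\newcommand{\eps}{\varepsilon}
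\newcommand{\one}{\mathbf 1}
\newcommand{\tD}{\tilde\Delta}
\newcommand{\np}{\nabla^\perp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Ergodicity of the 2D stochastic Navier--Stokes equations\\ in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Navier--Stokes equations on the two-dimensional torus with an additive forcing that is white in time and whose $k$th Fourier mode has amplitude $O(|k|^\gamma)$. For every $\gamma<1$, which is the whole subcritical range, and for arbitrary intensity, we prove global well-posedness, uniform in time bounds, and the existence of an invariant measure with Gaussian tails. For non-degenerate noise we prove exponential mixing. The range of $\gamma$ and the tail exponent are both sharp.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
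This article is about the long time behaviour of
\begin{equation}\label{e:SNS}
\partial_t u=\Delta u-\mathbf P\dv(u\otimes u)+\xi ,
\end{equation}
where $u$ is a mean-free, divergence-free field on $\T^2=\R^2/\mathbf Z^2$ and $\mathbf P$ is the Leray projection. We work with the following class of noises.

\begin{assumption}\label{as:noise}
For $k\in\mathbf Z^2\setminus\{0\}$, let $k^\perp=(k_2,-k_1)$ and $e_k(x)=i\frac{k^\perp}{|k|}e^{2\pi ik\cdot x}$. Let $B_k$ be standard complex Brownian motions, independent apart from the relation $B_{-k}=\bar B_k$. Then $\xi=\sum_k\phi_k\dot B_ke_k$, where $\phi_{-k}=\bar\phi_k$ and, for some $\gamma\in[0,1)$ and $A<\infty$,
\[
\|\phi\|_\gamma:=\sup_k|k|^{-\gamma}|\phi_k|\le A .
\]
\end{assumption}

If $|\phi_k|\asymp|k|^\gamma$, the linear equation has solutions of regularity just below $-\gamma$. Thus \eqref{e:SNS} is singular for $\gamma\ge0$ and subcritical exactly for $\gamma<1$.

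For space-time white noise ($\phi_k=1$), Da Prato and Debussche \cite{DPD02} built global solutions from the explicit Gaussian invariant measure. Hairer and Rosati \cite{HR24} treated more regular perturbations of white noise by energy estimates, with a bound that grows double exponentially in time. The closest result to ours is due to Hairer and Zhao \cite{HZ25}. They assume that $\limsup|\phi_k|$ is below a small constant. They obtain uniform in time bounds, an invariant measure with tails $\exp(-c\sqrt K)$, and exponential mixing when $\inf|\phi_k|>0$. They leave open whether an invariant measure exists at large intensity.

For $\gamma>0$, both global existence and the existence of an invariant measure are recorded as open by Coe, Hairer and Tolomeo \cite[Section~2]{CHT25}, where $\alpha=-\gamma$. Convex integration gives non-unique weak solutions for some noises rougher than white noise \cite{LZ24}, but does not control the regularised equations. Recent a priori bounds for other singular equations without strong damping include \cite{BC24,BCHZ26,Ji26}.

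We answer both questions for all $\gamma<1$. There are two ingredients. The first is a polynomial change of variables which turns \eqref{e:SNS} into an It\^o equation with locally Lipschitz coefficients. The second is a decomposition of the solution in which the stream function of the rough part is \emph{transported} by the finite energy part. The size of the rough part then does not depend on the energy, and the borderline logarithms of \cite{HR24,HZ25} do not appear.

Several ideas are borrowed. The Lyapunov function, the use of It\^o's formula in the energy estimate and the route to mixing come from \cite{HZ25}. Adapting the rough part to the large part of the solution is in the spirit of \cite{HR24} and of the covariant stochastic objects of Bringmann and Cao \cite{BC24}. The change of variables is a normal form in the sense of Poincar\'e and Shatah \cite{Sha85}, used like a Zvonkin transform \cite{Zvo74}. Related expansions of the generator appear in \cite{GJ13,GP20}, where they rely on a Gaussian invariant measure. We use neither such a measure nor regularity structures.

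\subsection{Main results}
Fix $\beta\in(\gamma,1)$ and let $\xX$ be the closure in $\cC^{-\beta}$ of the smooth, mean-free, divergence-free fields. For $\alpha>0$ set
\[
V_\alpha(u):=\inf\{\|u-y\|_{L^2}:\ \|y\|_{\cC^{-\beta}}\le\alpha\}.
\]
Up to an additive error of at most $\alpha$, this is the Lyapunov function of \cite{HZ25}. It is finite and lower semicontinuous on $\xX$. Let $u^n$ be the classical solution of \eqref{e:SNS} with noise $P_{\le n}\xi$ and initial datum $P_{\le n}x$, where $P_{\le n}$ is a smooth frequency cutoff.

\begin{thm}\label{thm:main}
Let $\xi$ satisfy Assumption~\ref{as:noise}.
\begin{enumerate}
\item For all $x\in\xX$ and $T>0$, $u^n$ converges in probability in $C([0,T];\xX)$. The limits form a Feller Markov process, whose semigroup we denote by $\pP_t$.
\item For every $\alpha>0$ there are $C,c,\rho_0>0$, depending only on $A,\gamma,\beta,\alpha$, such that for all $x\in\xX$, $t\ge1$ and $\rho\in(0,\rho_0]$,
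\begin{equation}\label{e:main}
\big(\pP_te^{\rho V_\alpha^2}\big)(x)\le\exp\big(C\rho\,(e^{-ct}V_\alpha(x)^2+1)\big).
\end{equation}
The same bound holds for $u^n$, uniformly in $n$.
\item There is an invariant probability measure on $\xX$, and every such measure satisfies
\[
\mu_\star(V_\alpha\ge K)\le Ce^{-\rho_0K^2}\qquad\text{for all }K>0.
\]
\end{enumerate}
\end{thm}

\begin{rmk}
For bounded $\phi$, the solution of \cite{DPD02,HZ25} is the limit of the same approximations, so it agrees with ours. Chebyshev's inequality turns \eqref{e:main} into
\[
\big(\pP_tV_\alpha^N\big)(x)\le C^Ne^{-cNt/2}V_\alpha(x)^N+(CN)^{N/2},\qquad N\ge1 .
\]
The corresponding bound in \cite{HZ25} has $(CN)^{2N}$ as its last term. For $x\in L^2\cap\xX$, our proof also covers $t\in[0,1]$, with $\|x\|_{L^2}$ in place of $V_\alpha(x)$.
\end{rmk}

\begin{rmk}[Sharpness]
For $\phi_k=1$ the invariant measure is Gaussian, so the power $K^2$ cannot be improved. Next, take $\phi_k=|k|^\gamma\one_{|k|\le n}$. The energy and enstrophy balances for a stationary solution \cite{KS12} give $\EE\|\nabla u\|_{L^2}^2\asymp n^{2+2\gamma}$ and $\EE\|\Delta u\|_{L^2}^2\asymp n^{4+2\gamma}$. By interpolation, $\EE\|u\|_{H^{-s}}^2\gtrsim n^{2(\gamma-s)}$ for $s\ge0$. Since $\|u\|_{H^{-s}}\lesssim V_\alpha(u)+\alpha$ for $s>\beta$, the bound \eqref{e:main} cannot hold uniformly in the cutoff if $\beta<\gamma$. In particular, for $\gamma=1$ it fails for every $\beta<1$.
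\end{rmk}

\begin{thm}\label{thm:mixing}
Assume in addition that $\inf_k|k|^{-\gamma_0}|\phi_k|>0$ for some $\gamma_0>2\beta-1$. Then the invariant measure $\mu_\star$ is unique, and there are $C,c>0$ such that
\[
\|\pP_t(x,\cdot)-\mu_\star\|_{TV}\le C(1+V_\alpha(x))e^{-ct},\qquad t\ge0,\ x\in\xX .
\]
\end{thm}

This covers every noise with $|\phi_k|\asymp|k|^\gamma$, by taking $\beta$ close to $\gamma$. We do not address uniqueness for degenerate noise. As in \cite{HZ25}, the tail bound concerns $V_\alpha$ and not the norm of $\xX$.

\subsection{Notations}
We write $\|\cdot\|=\|\cdot\|_{L^2}$, $\np=(\partial_2,-\partial_1)$ and $a\otimes_sb=\frac12(a\otimes b+b\otimes a)$. Functions on $\T^2$ are viewed as periodic functions on $\R^2$. The letters $L,M,N$ range over $\{1,2,4,\dots\}$.

Fix a smooth radial $\varphi$ with $\varphi=1$ on $|k|\le1$ and $\varphi=0$ on $|k|\ge2$. Let $P_{\le\lambda}$ have symbol $\varphi(k/\lambda)$, and set
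\[
P_{>\lambda}=1-P_{\le\lambda},\quad \Delta_N=P_{\le N}-P_{\le N/2},\quad \tD_N=P_{\le2N}-P_{\le N/4},\quad f_N=\Delta_Nf .
\]
Then $\tD_N\Delta_N=\Delta_N$. We write $\Pi_\lambda$ for the sharp projection onto $|k|\ge\lambda$, and $\|f\|_{\cC^r}=\sup_NN^r\|f_N\|_{L^\infty}$. The spectrum of a function is the support of its Fourier transform. A \emph{kernel at scale $N$} is a function $k_N=N^2k(N\cdot)$, with $k$ in a fixed bounded set of Schwartz functions. Bernstein's inequality, Besov embeddings and product laws are used as in \cite[Chapter~2]{BCD11}.

Nonlinear maps are first defined on smooth mean-free functions and then extended by continuity. Implicit constants may depend on $A$ and on the exponents, but never on the support of $\phi$.

\subsubsection*{Organisation of the article}
Section~\ref{sec:prelim} collects the tools and explains the strategy. Section~\ref{sec:normal} constructs the normal form, and Section~\ref{sec:bound} proves the a priori bound. Theorem~\ref{thm:main} is proved in Section~\ref{sec:wp} and Theorem~\ref{thm:mixing} in Section~\ref{sec:mixing}.

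\section{Preliminaries and strategies}\label{sec:prelim}
\subsection{The stream function}
Write $u=\np\psi$ with $\psi$ mean-free. For a matrix field $G$, define the mean-free scalar $\rR G$ by $\np\rR G=-\mathbf P\dv G$. The symbol of $\rR$ is homogeneous of degree zero and smooth away from the origin, and $\rR$ annihilates constants. With $Q(f,g):=\rR(\np f\otimes_s\np g)$, equation \eqref{e:SNS} reads
\begin{equation}\label{e:psi}
\md\psi=(\Delta\psi+Q(\psi,\psi))\,\md t+\Gamma\,\md W .
\end{equation}
Here $W=\sum_kB_ke^{2\pi ik\cdot x}$, and $\Gamma$ has symbol $\phi_k/(2\pi|k|)$. Thus $\|\Pi_\lambda\Gamma\|_{L^2\to L^2}\lesssim\lambda^{\gamma-1}$. We let $\eta$ be an independent copy of $\Gamma W(1)$, and $\EE_\eta$ the expectation over $\eta$ alone.

\begin{lem}\label{le:identity}
Set $Hf:=(\np_i\np_jf)_{i,j}$. For smooth $f$ and $g$,
\begin{equation}\label{e:identity}
2Q(f,g)=-\np f\cdot\nabla g-2\rR(g\,Hf).
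\end{equation}
\end{lem}
\begin{proof}
Let $a=\np f$. We have $2\np Q(f,g)=-\mathbf P(a\cdot\nabla\np g+\np g\cdot\nabla a)$. The divergence-free field $\np(a\cdot\nabla g)$ has components $a\cdot\nabla\np_jg+\partial_lg\,\np_ja_l$. Also $\np g\cdot\nabla a_j=-\partial_lg\,\np_la_j$ and $\dv Hf=0$. Hence $\np(2Q(f,g)+a\cdot\nabla g)=2\mathbf P\dv(g\,Hf)$.
\end{proof}

\subsection{Preliminaries}
For an exponent $m\ge2$, put $K_L(x)=L^2(1+L|x|)^{-2m}$ and
\[
\mM_Lh(x):=\sup_{y\in\R^2}\frac{|h(y)|}{(1+L|x-y|)^m},\qquad \aA_Lh:=(K_L*|h|^2)^{1/2}.
\]
Thus $\mM_L$ is Peetre's maximal function and $\aA_L$ is a local $L^2$ average.

\begin{lem}\label{le:max}
Let $N\gtrsim L$. Then $\|\aA_Lh\|\lesssim\|h\|$, $\|\aA_Lh\|_{L^\infty}\lesssim L\|h\|$, and
\[
|k_N*h|\lesssim K_N*|h|\lesssim\aA_Nh,\qquad \aA_L\aA_Nh\lesssim\aA_Lh,\qquad \mM_L\aA_Nh\lesssim\tfrac NL\aA_Lh .
\]
If $h$ has spectrum in $|k|\lesssim N$, then $|h|\lesssim K_N*|h|$, and $(\mM_Lh)^p\lesssim(N/L)^2K_L*|h|^p$ for $p\ge2$.
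\end{lem}
\begin{proof}
Use Jensen's inequality, $K_N*K_L\lesssim K_L$, and the bound
\[
(1+L|x-y|)^{-2m}K_N(y-y')\lesssim(N/L)^2K_L(x-y').
\]
For the last assertion, write $h=k_N*h$ for a suitable kernel.
\end{proof}

The next lemma is the commutator estimate of DiPerna and Lions \cite{DL89}.

\begin{lem}\label{le:comm}
If $\dv b=0$, then
\begin{equation}\label{e:comm}
[k_N*,b\cdot\nabla]z(x)=\int\nabla k_N(y)\cdot(b(x-y)-b(x))\,z(x-y)\,\md y .
\end{equation}
For $r\in[0,1]$, its $H^r$ norm is at most $CN^r\|\nabla b\|\,\|z\|_{L^\infty}$.
\end{lem}
\begin{proof}
Integration by parts gives \eqref{e:comm}, and hence the case $r=0$. For $r=1$, use $\partial_i[k_N*,b\cdot\nabla]z=[\partial_ik_N*,b\cdot\nabla]z-\partial_ib\cdot\nabla k_N*z$. Then interpolate.
\end{proof}

\begin{lem}\label{le:conv}
Let $f$, $G$ and $g$ be adapted, with $\|\Pi_\lambda G_s\|_{L^2\to L^2}\le\lambda^{-a}g_s$ for all $\lambda\ge1$. If $r<a$ and $p$ is large, then, locally uniformly in $T$,
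\[
\EE\sup_{t\le T}\Big\|\int_0^te^{(t-s)\Delta}(f_s\,\md s+G_s\,\md W_s)\Big\|_{\cC^r}^p\lesssim\EE\int_0^T\big(\|f_s\|^p_{\cC^{a-2}}+g_s^p\big)\,\md s .
\]
\end{lem}
\begin{proof}
The drift is handled by heat smoothing and H\"older's inequality. For the noise we use the factorisation method \cite[Section~5.3]{DZ14}. Let $\kappa>1/p$ and $I_t=\int_0^t(t-s)^{-\kappa}e^{(t-s)\Delta}G_s\md W_s$. By Bernstein's inequality, $\|\Delta_Ne^{t\Delta}G_s\|_{L^2\to L^\infty}\lesssim N^{1-a}e^{-cN^2t}g_s$. The Burkholder--Davis--Gundy inequality at each point, followed by Young's inequality in time, gives
\[
\EE\int_0^T\|\Delta_NI_t\|_{L^p}^p\,\md t\lesssim N^{p(2\kappa-a)}\,\EE\int_0^Tg_s^p\,\md s .
\]
This bounds $I$ in $L^p(\Omega\times[0,T];\cC^r)$ as soon as $r+2/p+2\kappa<a$, which suffices.
\end{proof}

\subsection{Strategy}
Write $\psi=\chi+\Psi$ and $w=\np\chi$. Suppose that the rough part solves
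\begin{equation}\label{e:ideal}
\md\Psi+w\cdot\nabla\Psi\,\md t=(\Delta\Psi+Q(\Psi,\Psi))\,\md t+\Gamma\,\md W .
\end{equation}
Then Lemma~\ref{le:identity} gives $\partial_t\chi=\Delta\chi+Q(\chi,\chi)-2\rR(\Psi H\chi)$. In the energy estimate for $w$, the last term costs at most $C\|\Psi\|_{L^\infty}\|\nabla w\|^2$. So it suffices to keep $\Psi$ small in $L^\infty$, however large $w$ is. This is plausible for two reasons. Subcriticality means that $\Psi$ is H\"older continuous, and transport does not increase the supremum norm.

The obstacle is the singular term $Q(\Psi,\Psi)$. We remove it by writing $\Psi=v+\Theta(v)$ for a polynomial $\Theta$ which almost commutes with transport. We then build $v$ from transported dyadic pieces, each confined by a maximum principle. This solves \eqref{e:ideal} up to errors which the dissipation absorbs.

\section{Normal form}\label{sec:normal}
Throughout this section $0<\delta<1-\gamma$, and $\phi$ has finite support.

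\subsection{Local polynomials}
Given $c>0$ and $m\ge2$, define
\[
f^*_{L,r}:=\sup_{N\ge cL}N^r\mM_Lf_N .
\]
We consider families of polynomial maps $v\mapsto G(v)$ which have bounded degree and commute with translations. Their terms of degree zero are constant functions. These will always be annihilated by $\rR$, so we drop them.

We write $G\prec_La$ if there is $c>0$, fixed for the family, such that for \emph{every} $m$ each homogeneous part of $G$, viewed as a multilinear map, satisfies
\begin{equation}\label{e:prec}
|G(f_1,\dots,f_n)(x)|\lesssim_ma\prod_{i=1}^n(f_i)^*_{L,\delta}(x).
\end{equation}
Such a $G$ depends only on the modes $|k|\ge cL/2$ of $v$. For smooth $v$ the right-hand side decays rapidly in $L$, so the series below converge. We use the same notation for expressions such as $\mM_MG$, meaning that the bound holds for each multilinear part of $G$.

Three rules will be used without comment.
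\begin{itemize}
\item Bounds multiply under products.
\item If $G\prec_Ma$ and $M\gtrsim L$, then $G\prec_La$.
\item We have $f^*_{L,r}(y)\le(1+L|x-y|)^mf^*_{L,r}(x)$. Hence $G\prec_La$ and $M\gtrsim L$ imply $k_M*G\prec_La$ and $\mM_MG\prec_La$, provided that the exponent in $\mM_M$ is large enough.
\end{itemize}
The last proviso is harmless, since our bounds hold for all exponents. For the same reason, extra powers of $1+L|x-y|$ are absorbed.

\begin{defn}\label{def:classes}
Let $s\ge2\delta$.
\begin{enumerate}
\item A \emph{regular term} of order $s$ is a sum $\bB=\sum_L\bB_L$, where $\bB_L(v)$ has spectrum in $|k|\gtrsim L$ and $\Delta_N\bB_L\prec_LL^{2-s}$ uniformly in $N$.
\item A \emph{source} of order $s$ is a sum $\bB+\rR\sum_LG_L$, where $\bB$ is regular of order $s$ and $G_L\prec_LL^{2-s}$.
\item A \emph{corrector} of order $s$ is a sum $\Theta=\rR\sum_LF_L$ with the following properties. Each $F_L$ has no linear part, and $F_L(v)$ has spectrum in $|k|\le L$. It is \emph{triangular}: for all $\lambda\ge1$, $\Pi_\lambda F_L(v)$ depends only on $\Pi_{2\lambda}v$. Finally, whenever $\tau_i\ge0$ and $\sum\tau_i<2$, we have, in the sense of \eqref{e:prec},
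\begin{equation}\label{e:corr}
|F_L(f_1,\dots,f_n)|\lesssim L^{\sum\tau_i-s}\prod_i(f_i)^*_{L,\delta-\tau_i}.
\end{equation}
\end{enumerate}
\end{defn}

Each class is a vector space, and it decreases as $s$ increases. A corrector of order $s$ satisfies
\begin{equation}\label{e:blocks}
\Delta_N\Theta=\Delta_N\rR\sum_{L\ge N/2}F_L\prec_NN^{-s},\qquad P_{>N}\Theta\prec_NN^{-s}.
\end{equation}
The identity map satisfies the same two bounds with $s=\delta$.

\begin{lem}\label{le:linear}
For every source $S$ of order $s$, there are a corrector $\Theta$ and a regular term $\bB$, both of order $s$, such that
\[
D\Theta(v)[\Delta v]-\Delta\Theta(v)+\bB(v)=S(v).
\]
\end{lem}
\begin{proof}
Write $S=\bB^0+\rR\sum G_L$, and let $c\le1$ be the constant in \eqref{e:prec} for $G_L$. Set $G_L^\flat=P_{\le cL/8}G_L$. This map has spectrum in $|k|\le cL/4$ and depends only on the modes $|k|\ge cL/2$, so it is triangular. Its linear part is a Fourier multiplier, and therefore vanishes. Define
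\[
F_L(v):=-\int_0^\infty G_L^\flat(e^{t\Delta}v)\,\md t,\qquad\text{so that}\qquad DF_L(v)[\Delta v]=G_L^\flat(v).
\]
The kernel of $e^{t\Delta}\tD_N$ is bounded by $Ce^{-c'tN^2}K_N$. Hence
\[
(e^{t\Delta}f)^*_{L,\delta}\lesssim t^{-\tau/2}e^{-c''tL^2}f^*_{L,\delta-\tau},\qquad\tau\ge0 .
\]
Integrating in $t$ gives \eqref{e:corr}. Set $\Theta=\rR\sum F_L$ and $\bB=\bB^0+\rR\sum(G_L-G_L^\flat)+\Delta\Theta$. The second term is regular by the definition of $G_L^\flat$. The third is regular by \eqref{e:blocks}.
\end{proof}

\subsection{Multilinear estimates}
We separate the transport of high frequencies by low frequencies from the rest of $Q$. Set
\begin{align*}
\tT(f,g)&:=\sum_L\np f_L\cdot\nabla P_{>8L}g,\\
\hat Q(f,g)&:=\rR\sum_L\Big(\np f_L\otimes_s\np(g_L+2g_{2L}+2g_{4L}+2g_{8L})-2(P_{>8L}g)Hf_L\Big).
\end{align*}
By Lemma~\ref{le:identity}, $Q(f,f)=\hat Q(f,f)-\tT(f,f)$.

\begin{lem}\label{le:multi}
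Let each of $\Psi_1,\Psi_2$ be a corrector or the identity, of orders $s_1,s_2$. Here the identity is given order $\delta$. Let $\Theta=\rR\sum F_M$ be a corrector of order $s$, and let $\bB$ be regular of order $s'$. Then
\begin{enumerate}
\item $\hat Q(\Psi_1,\Psi_2)$ is a source of order $s_1+s_2$;
\item $D\Theta[\bB]$ is a source of order $s+s'-\delta$;
\item $D\Theta[\tT(\Psi_1,v)]-\tT(\Psi_1,\Theta)$ is a source of order $s+s_1$.
\end{enumerate}
\end{lem}
\begin{proof}
The first claim follows from \eqref{e:blocks}. For the others, fix $\tau\in(2-\delta,2)$. We apply \eqref{e:corr} with a single non-zero $\tau_i$.

\smallskip\noindent\textit{Proof of 2.} For $L\le M$, the exponent $\tau_i=\delta$ gives $DF_M[\bB_L]\prec_LM^{\delta-s}L^{2-s'}$. The sum over $M\ge L$ is $\prec_LL^{2+\delta-s-s'}$.

For $L>M$, the exponent $\tau$ and the spectral condition on $\bB_L$ give $DF_M[\bB_L]\prec_MM^{\tau-s}L^{2+\delta-\tau-s'}$. The power of $L$ is negative because $s'\ge2\delta$. So the sum over $L>M$ is $\prec_MM^{2+\delta-s-s'}$.

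\smallskip\noindent\textit{Proof of 3.} Let $b=\np\Delta_L\Psi_1$, so that $b\prec_LL^{1-s_1}$ and $\nabla b\prec_LL^{2-s_1}$. We have to sum
\begin{equation}\label{e:LM}
\rR DF_M[b\cdot\nabla P_{>8L}v]-b\cdot\nabla P_{>8L}\rR F_M
\end{equation}
over $L$ and $M$. Choose $C_0$ so large that $F_M$ depends only on the modes $|k|>18L$ whenever $M>C_0L$.

Suppose first that $M\le C_0L$. The function $b\cdot\nabla P_{>8L}v$ has spectrum in $|k|\ge6L$, and its $N$th block is $\prec_LL^{1-s_1}N^{1-\delta}$. Therefore $DF_M[b\cdot\nabla P_{>8L}v]\prec_MM^{\tau-s}L^{2-\tau-s_1}$. The sum over $L\ge M/C_0$ is $\prec_MM^{2-s-s_1}$. The second term in \eqref{e:LM} vanishes unless $M\asymp L$, and these terms sum to a regular term of order $s+s_1$.

Now let $M>C_0L$. We may remove $P_{>8L}$ from the argument of $DF_M$. Since $F_M$ commutes with translations,
\begin{equation}\label{e:galileo}
\bar b\cdot\nabla F_M(v)=DF_M(v)[\bar b\cdot\nabla v]\qquad\text{for every constant vector }\bar b .
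\end{equation}
Thus \eqref{e:LM} equals
\[
\rR G_{L,M}+\rR P_{\le8L}\dv(bF_M)+\sum_{N>8L}[\Delta_N\rR,b\cdot\nabla]F_M ,
\]
where $G_{L,M}(x)=DF_M[(b-b(x))\cdot\nabla v](x)$.

We have $|b(y)-b(x)|\le M^{-1}(1+M|x-y|)\sup_{[x,y]}|\nabla b|$. So \eqref{e:corr} with $\tau_i=1$ gives $G_{L,M}\prec_LM^{1-s}M^{-1}L^{2-s_1}$. Next, $P_{\le8L}\dv(bF_M)\prec_LL^{2-s_1}M^{-s}$. Finally, the $N$th commutator has spectrum in $N/4\le|k|\le4N$, and by \eqref{e:comm} it is $\prec_LL^{2-s_1}M^{-s}$. Summing over $M>C_0L$ gives a source of order $s+s_1$.
\end{proof}

The noise enters the construction only through the next lemma.

\begin{lem}\label{le:ito}
Let $\Theta=\rR\sum F_L$ and $\Theta_1,\dots,\Theta_{l'}$ be correctors of orders $s$ and $s_1,\dots,s_{l'}$. For $0\le l\le l'$, put $g=D\Theta_1\cdots D\Theta_l\,\eta$ and $g'=D\Theta_{l+1}\cdots D\Theta_{l'}\,\eta$, with all derivatives taken at $v$. Then $\EE_\eta D^2\Theta[g,g']$ is a source of order
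\[
s+2(1-\gamma-\delta)+\sum_{i\le l'}(s_i-\delta).
\]
\end{lem}
\begin{proof}
By Lemma~\ref{le:max}, $\mM_Lh_N\lesssim(N/L)\aA_Lh$. So \eqref{e:corr} with $\tau_i=1+\delta$ gives
\begin{equation}\label{e:L2}
|DF_L[h]|\prec_LL^{\delta-s}\aA_Lh .
\end{equation}
Here $\prec$ refers to the dependence on $v$, and the bound holds for any exponent in $\aA_L$. Summing over $N'\ge N/2$ and $L\ge N'/2$, and using Lemma~\ref{le:max}, we get for each corrector
\[
\aA_N(P_{>N/4}D\Theta_i\,h)\prec_NN^{\delta-s_i}\aA_Nh .
\]
By triangularity, $\Delta_ND\Theta_1\cdots D\Theta_l\,h$ does not change if we insert $P_{>N/4}$ before each factor and replace $h$ by $\Pi_{N/2}h$. Put $\sigma=\sum_{i\le l}(s_i-\delta)$. It follows that
\[
|\Delta_ND\Theta_1\cdots D\Theta_l\,\Gamma h|\prec_NN^{1-\sigma}\|\Pi_{N/2}\Gamma h\|\lesssim N^{\gamma-\sigma}\|h\| .
\]
So $g_N(y)$ is Gaussian, with standard deviation $\prec_NN^{\gamma-\sigma}$. The last part of Lemma~\ref{le:max} then gives $\|\mM_Lg_N(x)\|_{L^p(\Omega)}\prec_L(N/L)^{2/p}N^{\gamma-\sigma}$ for $N\gtrsim L$.

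Fix $\tau\in(\gamma+\delta,1)$, take $p$ large, and sum over $N$ to find
\[
\|g^*_{L,\delta-\tau}(x)\|_{L^2(\Omega)}\prec_LL^{\gamma+\delta-\tau-\sigma}.
\]
The same holds for $g'$, with the corresponding $\sigma'$. Using the exponent $\tau$ in two slots of \eqref{e:corr}, we obtain $\EE_\eta D^2F_L[g,g']\prec_LL^{2\gamma+2\delta-s-\sigma-\sigma'}$. This map commutes with translations because $\eta$ is stationary.
\end{proof}

\subsection{The change of variables}
\begin{prop}\label{pr:normal}
There is a corrector $\Theta$ of order $2\delta$ such that $\Psi:=\mathrm{id}+\Theta$ is a smooth diffeomorphism of the closure of the smooth functions in $\cC^\delta$. Both $\Psi$ and $\Psi^{-1}$ preserve smooth functions, as well as functions with spectrum in a given ball. Put $\Sigma(v):=D\Psi(v)^{-1}$. For smooth $v$, we have
\begin{equation}\label{e:normal}
\Delta\Psi+Q(\Psi,\Psi)=D\Psi[\Delta v+\nN(v)]+\tfrac12\EE_\eta D^2\Theta[\Sigma\eta,\Sigma\eta]+\eE(v).
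\end{equation}
Here $\nN$ is a polynomial of bounded degree which commutes with translations and vanishes at $0$. On bounded subsets of $\cC^\delta$, the following hold.
\begin{enumerate}
\item The maps $\Theta$, $\nN$, $\eE$, $\Psi^{-1}$ and $\Sigma$ are bounded with values in $\cC^{2\delta}$, $\cC^{2\delta-2}$, $\cC^\delta$, $\cC^\delta$ and the operators on $\cC^\delta$, respectively.
\item $D\Psi$ is bounded on $H^r$ for each $r\ge0$. Moreover, $\Pi_\lambda\Sigma=\Pi_\lambda\Sigma\Pi_\lambda$, and $\lambda^\delta\Pi_\lambda(\Sigma-1)$ is bounded on $L^2$ uniformly in $\lambda\ge1$.
\item All these objects are Lipschitz, in the norms just stated, jointly in $v\in\cC^\delta$ and in $\phi$ for the norm $\|\cdot\|_\gamma$.
\end{enumerate}
\end{prop}
\begin{proof}
\textit{Step 1: iteration.} Fix $l_0\ge3/\delta$. Given a corrector $\Theta$ and a regular term $\bB$, let $\Psi=\mathrm{id}+\Theta$ and $\Sigma_0=\sum_{l\le l_0}(-D\Theta)^l$. Define the defect
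\[
S:=\Delta\Psi+Q(\Psi,\Psi)-D\Psi[\Delta v-\tT(\Psi,v)+\bB]-\tfrac12\EE_\eta D^2\Theta[\Sigma_0\eta,\Sigma_0\eta].
\]
Then $S=\iI(\Theta,\bB)-(D\Theta[\Delta v]-\Delta\Theta+\bB)$, where
\[
\iI(\Theta,\bB)=\hat Q(\Psi,\Psi)+\big(D\Theta[\tT(\Psi,v)]-\tT(\Psi,\Theta)\big)-D\Theta[\bB]-\tfrac12\EE_\eta D^2\Theta[\Sigma_0\eta,\Sigma_0\eta].
\]
For $(\Theta,\bB)=(0,0)$, the defect $\hat Q(v,v)$ is a source of order $2\delta$.

Suppose that $\Theta$ and $\bB$ have order $2\delta$, and that the defect is a source of order $s\ge2\delta$. Let $(\Theta',\bB')$ be given by Lemma~\ref{le:linear}. The defect of $(\Theta+\Theta',\bB+\bB')$ is $\iI(\Theta+\Theta',\bB+\bB')-\iI(\Theta,\bB)$. This is a finite sum of terms of the types in Lemmas~\ref{le:multi} and~\ref{le:ito}, each with at least one primed factor. It is therefore a source of order $s+\min\{\delta,2(1-\gamma-\delta)\}$.

After a number of steps that depends only on $\gamma$ and $\delta$, the defect $S$ has order $3$, and so it is bounded in $\cC^0$. We fix this $\Theta$ and set
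\[
\nN:=-\tT(\Psi,v)+\bB+S .
\]
The bound on $\Theta$ is \eqref{e:blocks}. For $\nN$, note that the $N$th blocks of both $\tT(\Psi,v)$ and $\bB$ are $O(N^{2-2\delta})$.

\smallskip\noindent\textit{Step 2: inversion.} By \eqref{e:L2}, $\|DF_Lh\|\lesssim L^{-\delta}\|\Pi_{cL/2}h\|$. So $D\Theta$ maps $H^r$ to $H^{r+\delta/2}$ for $r\ge0$, and $\|\Pi_\lambda D\Theta\|_{L^2\to L^2}\lesssim\lambda^{-\delta}$. Since $\Pi_\lambda D\Theta=\Pi_\lambda D\Theta\Pi_{2\lambda}$, we get
\begin{equation}\label{e:neumann}
\|\Pi_\lambda(D\Theta)^l\|_{L^2\to L^2}\le a_l\lambda^{-l\delta},\qquad a_l:=C^l2^{-\delta l(l-1)/2}.
\end{equation}
Hence $\Sigma=\sum_l(-D\Theta)^l$ converges on $L^2$ and satisfies the claims in 2. It also converges on $\cC^\delta$. Indeed, $D\Theta$ is bounded on $\cC^\delta$, and a fixed power of it maps $L^2$ into $H^2\subset\cC^\delta$. The same arguments apply to averages of $D\Theta$ along segments. Thus $\|v-v'\|_{\cC^\delta}\lesssim\|\Psi(v)-\Psi(v')\|_{\cC^\delta}$ for $v,v'$ in a bounded set.

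Now let $\|\psi\|_{\cC^\delta}\le R$. On the ball of radius $2R$, the map $\rR\sum_{L>N_0}F_L$ has size and Lipschitz constant $O(N_0^{-\delta})$. For large $N_0=N_0(R)$ we can therefore solve $v^0+\rR\sum_{L>N_0}F_L(v^0)=\psi$ in that ball. Put $v^{j+1}=\psi-\Theta(v^j)$. By triangularity, $v^{j+1}-v^j$ has spectrum in $|k|\le2^{-j}N_0$. The iteration thus stops after at most $2+\log_2N_0$ steps, at a preimage of $\psi$ whose norm is bounded in terms of $R$.

Smoothness of $\Psi^{-1}$ follows from the inverse function theorem. If $\psi$ has bounded spectrum, the same iteration started from $0$ shows that $\Psi^{-1}(\psi)$ has spectrum in the same ball. Finally, \eqref{e:corr} gives $\|\Theta(v)\|_{\cC^{r+\delta}}\lesssim\|v\|_{\cC^r}$ for $r\ge\delta$, on bounded subsets of $\cC^\delta$. So $\Psi^{-1}$ preserves smooth functions.

\smallskip\noindent\textit{Step 3: the remainder.} The identity \eqref{e:normal} holds with
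\begin{equation}\label{e:rem}
\eE=-D\Theta[S]-\tfrac12\sum_{\max(l,l')>l_0}\EE_\eta D^2\Theta[(-D\Theta)^l\eta,(-D\Theta)^{l'}\eta].
\end{equation}
By \eqref{e:corr}, $\|DF_L[S]\|_{L^\infty}\lesssim L^{-\delta}\|S\|_{\cC^0}$, so the first term is bounded in $\cC^\delta$. By \eqref{e:neumann} and Bernstein's inequality, $\Delta_N(D\Theta)^l\eta(x)$ has standard deviation at most $a_lN^{\gamma-l\delta}$, after enlarging $C$. As in Lemma~\ref{le:ito}, the contribution of $F_L$ to the term $(l,l')$ is then at most $Ca_la_{l'}L^{2\gamma-(l+l')\delta}\le Ca_la_{l'}L^{-1}$ in $L^\infty$. The series therefore converges in $\cC^\delta$.

\smallskip\noindent\textit{Step 4: Lipschitz bounds.} We use A.~A.~Markov's inequality. It states that a polynomial of degree $n$, bounded by $1$ on an interval of length at least $1$, has derivative at most $2n^2$ there.

Each expectation $\EE_\eta$ is linear in $q=(|\phi_k|^2)_k$. So $\Theta$, $\nN$ and $S$ are polynomials in $(v,q)$ of bounded degree. The terms of \eqref{e:neumann} and \eqref{e:rem} are polynomials of degree $O(1+l)$ and $O(1+l+l')$. Markov's inequality along rays turns the bounds above into Lipschitz bounds, and the decay of $a_l$ absorbs the degrees. In the variable $q$, we use rays from $q$ and from $q'$ towards $\max(q,q')$, so as to stay among non-negative sequences. The claim for $\Psi^{-1}$ follows from this and Step~2.
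\end{proof}

We record two consequences, valid on bounded subsets of $\cC^\delta$. The second claim of the proposition and Bernstein's inequality give
\begin{equation}\label{e:gauss}
\EE_\eta|\tD_N\Sigma\eta(x)|^2\lesssim N^{2\gamma},\qquad\text{hence}\qquad\EE_\eta\|\Sigma\eta\|^2_{\cC^{-r}}\lesssim1\quad\text{for }r>\gamma .
\end{equation}
Next, a multilinear map which commutes with translations adds frequencies. So $\tD_N\nN(P_{\le cN}v)=0$ for small $c$, and the Lipschitz bound gives
\begin{equation}\label{e:tame}
\|\tD_N\nN(v)\|_{L^\infty}\lesssim N^{2-2\delta}\|P_{>cN}v\|_{\cC^\delta}.
\end{equation}

\section{Uniform in time bound}\label{sec:bound}
Put $\bar\delta=1-\beta$, so that $u\in\cC^{-\beta}$ corresponds to $\psi\in\cC^{\bar\delta}$. Fix exponents
\begin{equation}\label{e:exponents}
\bar\delta/2<\theta<\delta<\bar\delta<\delta_+<\min\{2\theta,1-\gamma\}.
\end{equation}
Note that $\theta$ may be taken arbitrarily close to $\bar\delta$. This section is devoted to the following estimate.

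\begin{prop}\label{pr:main}
Let $\phi$ have finite support. Let $\psi$ solve \eqref{e:psi} with $\psi[0]=\chi_0+y$, where $\chi_0$ and $y$ are trigonometric polynomials and $\|y\|_{\cC^{\bar\delta}}\le\alpha$. Then there are adapted processes $Y,Z\ge0$ and a continuous local martingale $\mart$ with the following properties. The constant $C$ depends only on $A$, $\alpha$ and the exponents.
\begin{enumerate}
\item We have $Y_0\le C(\|\nabla\chi_0\|^2+1)$, $Y\le CZ$, and
\begin{equation}\label{e:drift}
\md Y\le(C-Z)\,\md t+\md\mart,\qquad\md\langle\mart\rangle\le CZ\,\md t .
\end{equation}
\item For $t\ge1$ we can write $\psi[t]=\chi'+y'$, with $\|y'\|_{\cC^{\delta_+}}\le C$, $\|\chi'\|_{H^1}^2\le CY_t$ and $\|\chi'\|_{H^2}^2\le CZ_t$.
\item If $\chi_0=0$, then $\sup_{t\le T}\|\psi[t]\|_{\cC^\theta}$ is bounded in probability for each $T$, uniformly in $\phi$ and $y$.
\end{enumerate}
\end{prop}

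\subsection{Ansatz}
We use Proposition~\ref{pr:normal} with the exponent $\delta$. Let $\eps,\mu>0$ be small constants, to be fixed below. Choose a dyadic $\Lambda$ such that $\Gamma$ and $y$ have spectrum in $|k|\le\Lambda/8$, and set
\[
\eps_N:=\eps N^{-\delta}\min\{1,\Lambda/N\}^3 .
\]
Let $\zeta:\R\to[0,1]$ be smooth, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. For $N\le\Lambda^3$, define scalar fields $z^N$ by
\begin{equation}\label{e:z}
\begin{aligned}
\md z^N={}&(\Delta z^N-w\cdot\nabla z^N-\mu N^2z^N)\,\md t\\
&+\zeta_N\big\{\tD_N(\mu N^2z^N+\nN(v))\,\md t+\tD_N\Sigma(v)\Gamma\,\md W\big\},
\end{aligned}
\end{equation}
where
\[
\zeta_N:=\zeta(z^N/\eps_N),\qquad v:=\sum_{N\le\Lambda^3}\Delta_Nz^N,\qquad\chi:=\psi-\Psi(v),\qquad w:=\np\chi .
\]
The fields $z^N$ are not localised in frequency. By triangularity, the noise term in \eqref{e:z} vanishes for $N>\Lambda$.

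As initial datum we take $z^N[0]=\tD_Nv_0$, with $v_0=P_{>N_0}\Psi^{-1}(y)$. Since $\Theta$ maps into $\cC^{2\delta}$, the function $\Psi^{-1}(y)$ is bounded in $\cC^{\bar\delta}$. Hence $|z^N[0]|\lesssim N^{-\bar\delta}$, and $z^N[0]$ vanishes unless $N_0/4\le N\le\Lambda$. We choose $N_0=N_0(\alpha,\eps)$ so that $|z^N[0]|\le\eps_N$. By triangularity, $y-\Psi(v_0)$ has spectrum in $|k|\le2N_0$. Therefore
\begin{equation}\label{e:w0}
\|w[0]-\np\chi_0\|_{H^1}\le C .
\end{equation}

The system \eqref{e:z} is a finite semilinear parabolic system with finite-dimensional noise. The field $w$ and the expressions in braces are smooth in space, and they depend smoothly on finitely many Fourier modes of $(z^N)_N$. So the system has a unique local solution in $H^2$.

Apply It\^o's formula to $\int(|z^N|-\eps_N)_+^3$. The transport term integrates to zero, and $\zeta_N$ vanishes where $|z^N|\ge\eps_N$. The remaining terms are non-positive, so
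\begin{equation}\label{e:maxp}
|z^N|\le\eps_N,\qquad\text{and hence}\qquad\|v\|_{\cC^\delta}+\|\Psi(v)\|_{\cC^\delta}\lesssim\eps .
\end{equation}
Under this bound the coefficients grow at most linearly in $H^2$, so the solution is global. Finally, \eqref{e:tame} gives, for all $N$,
\begin{equation}\label{e:Nbound}
\|\tD_N\nN(v)\|_{L^\infty}\lesssim N^{2-\delta}\eps_N .
\end{equation}

\subsection{The rough part}
We show that the cutoffs $\zeta_N$ are rarely active, whatever $w$ is. Fix a large $p$. For $\ell>0$, let $\Phi_\ell$ be the even convex function with
\[
\Phi_\ell(0)=\Phi_\ell'(0)=0,\qquad\Phi_\ell''(z)=\min\{|z/\ell|^{p-2},1\}.
\]
With constants depending only on $p$, we have
\[
\Phi_\ell\asymp z\Phi_\ell'\asymp z^2\Phi_\ell''\asymp\min\{\ell^2|z/\ell|^p,z^2\},\qquad(\Phi_\ell')^2\lesssim\Phi_\ell,\qquad|\partial_\ell\Phi_\ell|\lesssim\Phi_\ell/\ell .
\]
Distinguishing whether or not $|z|$ is much larger than $a$, we also find, for every $\kappa>0$,
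\begin{equation}\label{e:young}
a|\Phi_\ell'(z)|+a^2\Phi_\ell''(z)\le\kappa\Phi_\ell(z)+C_\kappa\Phi_\ell(a),\qquad a\ge0 .
\end{equation}
For a small $\nu>0$, set $\ell_N(t)=\eps_N(N^{\delta-\delta_+}+e^{-\nu N^2t})$ and
\[
\gG:=\sum_NN^{2+2\delta}\int\Phi_{\ell_N}(z^N),\qquad\dD:=\sum_NN^{4+2\delta}\int\Phi_{\ell_N}(z^N).
\]
Let $U_N=\{x\in\T^2:|z^N(x)|>\eps_N/2\}$. Since $\ell_N\le2\eps_N$, we have
\begin{equation}\label{e:UN}
N^{2+\delta}\eps_N|U_N|^{1/2}\lesssim\dD^{1/2}.
\end{equation}

\begin{lem}\label{le:rough}
For suitable $p,\mu,\nu$, and with constants that may depend on $\eps$, we have $\gG[0]\le C$ and
\[
\md\gG\le(C-\tfrac\mu2\dD)\,\md t+\md\mart_1,\qquad\md\langle\mart_1\rangle\le C\dD\,\md t .
\]
\end{lem}
\begin{proof}
Write $z=z^N$ and $\Phi=\Phi_{\ell_N}$. The transport term drops out of It\^o's formula, so the drift of $\int\Phi(z)$ is
\[
\int\Big(\partial_t\Phi-\Phi''|\nabla z|^2-\mu N^2z\Phi'+\zeta_N\Phi'\tD_N(\mu N^2z+\nN)+\tfrac12\zeta_N^2\Phi''\,\EE_\eta|\tD_N\Sigma\eta|^2\Big).
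\]
Here $z\Phi'\ge\Phi$ and $|\partial_t\Phi|\le C\nu N^2\Phi$.

For the term containing $\tD_Nz$ we argue as for the nonlinear Bernstein inequality in \cite{Dan01}. Write $\tD_Nz=N^{-1}\dv(k_N*z)$ and integrate by parts. Since $|\partial_z(\zeta_N\Phi')|\lesssim\Phi''$, this gives
\[
\mu N^2\int\zeta_N\Phi'\tD_Nz\le\int\Phi''|\nabla z|^2+C\mu^2N^2\int\Phi''(z)|k_N*z|^2 .
\]
By \eqref{e:young} and Jensen's inequality, the last integral is at most $C\int\Phi(z)$. These constants depend only on $p$.

By \eqref{e:Nbound} and \eqref{e:gauss}, the two remaining terms are bounded by $CN^2\int(a_N|\Phi'|+a_N^2\Phi'')$, where $a_N=N^{-\delta}\eps_N+N^{\gamma-1}\one_{N\le\Lambda}$. Choose $\mu$ and then $\nu$ small, and apply \eqref{e:young}. The drift is then at most
\[
-\tfrac\mu2N^2\int\Phi(z)+CN^2\Phi(a_N).
\]
Now $a_N/\ell_N\lesssim N^{-\kappa'}$, where $\kappa'=\min\{2\delta,1-\gamma\}-\delta_+>0$. So $\sum_NN^{4+2\delta}\Phi_{\ell_N}(a_N)\lesssim\sum_NN^{4-p\kappa'}$. Similarly $\gG[0]\lesssim\sum_NN^{2-p(\bar\delta-\delta)}$. Both sums are finite for large $p$.

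Finally, $\|\tD_N\Sigma\Gamma\|_{L^2\to L^2}\lesssim N^{\gamma-1}$ and $\|\Phi'(z^N)\|\lesssim N^{-2-\delta}\dD^{1/2}$. Therefore $\md\langle\mart_1\rangle\lesssim(\sum_NN^{\delta+\gamma-1})^2\dD\,\md t$, and the sum converges.
\end{proof}

\subsection{Energy estimate}
For a divergence-free field $b$, put $T_b:=\sum_N\Delta_N(b\cdot\nabla z^N)$. Applying $\Delta_N$ to \eqref{e:z} and summing over $N$, we get
\[
\md v=(\Delta v+\nN(v)-T_w-e)\,\md t+(\Sigma-\Upsilon)\Gamma\,\md W,
\]
where
\begin{align*}
e&=P_{>\Lambda^3}\nN+\sum_{N\le\Lambda^3}\Delta_N\big[(1-\zeta_N)\tD_N(\mu N^2z^N+\nN)\big],\\
\Upsilon h&=\sum_{N\le\Lambda}\Delta_N\big[(1-\zeta_N)\tD_N\Sigma h\big].
\end{align*}
We apply It\^o's formula to $\Psi(v)$, use \eqref{e:normal}, and subtract the result from \eqref{e:psi}. Together with \eqref{e:identity}, this gives
\begin{equation}\label{e:chi}
\md\chi=\big(\Delta\chi+Q(\chi,\chi)-2\rR(\Psi H\chi)+E_1+E_2\big)\,\md t+D\Psi\,\Upsilon\Gamma\,\md W,
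\end{equation}
where
\[
E_1=D\Psi[T_w]-w\cdot\nabla\Psi,\qquad E_2=\eE+D\Psi[e]+\tfrac12\EE_\eta D^2\Theta[\Upsilon\eta,(2\Sigma-\Upsilon)\eta].
\]

\begin{lem}\label{le:errors}
We have $\|E_1\|_{H^\theta}\le C\eps\|\nabla w\|$, with $C$ independent of $\eps$. With constants that may depend on $\eps$, we also have
\[
\|E_2\|_{H^\theta}^2\lesssim1+\dD,\qquad\EE_\eta\|D\Psi\,\Upsilon\eta\|_{H^{1+\theta}}^2\lesssim\dD,\qquad\|D\Psi\,\Upsilon\Gamma\|_{L^2\to L^2}\lesssim1 .
\]
\end{lem}
\begin{proof}
\textit{The term $E_1$.} Since $F_L$ has spectrum in $|k|\le L$,
\[
E_1=\sum_N[\Delta_N,w\cdot\nabla]z^N+\sum_L\sum_{N\le2L}\Big([\Delta_N\rR,w\cdot\nabla]F_L+\Delta_N\rR\big(DF_L[T_w]-w\cdot\nabla F_L\big)\Big).
\]
We have $\|F_L\|_{L^\infty}\lesssim\eps^2L^{-2\delta}$ and $\theta<\delta$. So Lemma~\ref{le:comm} gives the claimed bound for both sums of commutators. It remains to show that
\begin{equation}\label{e:sweep}
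\|DF_L[T_w]-w\cdot\nabla F_L\|\lesssim\eps^2L^{-2\delta}\|\nabla w\| .
\end{equation}
Fix $x$ and let $\bar w=P_{\le L}w(x)$. Since $T_{\bar w}=\bar w\cdot\nabla v$, the identity \eqref{e:galileo} gives
\[
(DF_L[T_w]-w\cdot\nabla F_L)(x)=DF_L[T_{w-\bar w}](x)-P_{>L}w(x)\cdot\nabla F_L(x).
\]
The second term satisfies \eqref{e:sweep} by Bernstein's inequality.

For the first term, write the transport in divergence form to get $|\Delta_NT_{w-\bar w}|\lesssim\eps N^{1-\delta}K_N*|w-\bar w|$. Decompose $w-\bar w=(P_{\le L}w-\bar w)+\sum_{M>L}w_M$. For $N\gtrsim L$, Lemma~\ref{le:max} yields
\[
\mM_L(K_N*|w-\bar w|)(x)\lesssim L^{-1}\aA_L\nabla w(x)+\sum_{M>L}\frac{\min\{M,N\}}L\,\aA_Lw_M(x).
\]
The $L^2$ norm in $x$ of the right-hand side is at most $CL^{-1}(N/L)^{1/4}\|\nabla w\|$. By \eqref{e:corr} with $\tau_i=3/2$, the $L^2$ norm of the first term is therefore bounded by a multiple of
\[
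\eps^2L^{3/2-2\delta}\sum_{N\gtrsim L}N^{-1/2}L^{-1}(N/L)^{1/4}\|\nabla w\|\lesssim\eps^2L^{-2\delta}\|\nabla w\| .
\]
This proves \eqref{e:sweep}.

\smallskip\noindent\textit{The term $E_2$.} The function $\eE$ is bounded in $\cC^\delta\subset H^\theta$, and $D\Psi$ is bounded on $H^\theta$. The factor $1-\zeta_N$ vanishes outside $U_N$. So \eqref{e:Nbound} and \eqref{e:UN} give
\[
\|e\|_{H^\theta}\lesssim\sum_{N>\Lambda^3}N^2\eps_N+\sum_NN^{\theta+2}\eps_N|U_N|^{1/2}\lesssim1+\dD^{1/2}.
\]
For the last part of $E_2$, fix $\tau\in(\gamma+\delta,1)$ and let $\Xi=\|\Sigma\eta\|_{\cC^{\delta-\tau}}$. Then $\EE_\eta\Xi^2\lesssim1$ by \eqref{e:gauss}, and $\|(2\Sigma-\Upsilon)\eta\|_{\cC^{\delta-\tau}}\lesssim\Xi$. For $N\le\Lambda$, \eqref{e:UN} reads $|U_N|^{1/2}\lesssim N^{-2}\dD^{1/2}$. Hence, by Lemma~\ref{le:max},
\[
\|(\Upsilon\eta)^*_{L,\delta-\tau}\|\lesssim\Xi\sum_{L\lesssim N\le\Lambda}\|\mM_L(K_N*\one_{U_N})\|\lesssim\Xi\sum_{L\lesssim N\le\Lambda}\frac NL|U_N|^{1/2}\lesssim\Xi L^{-2}\dD^{1/2}.
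\]
By \eqref{e:corr}, this part of $E_2$ has $H^\theta$ norm at most $C\sum_LL^{\theta+2\tau-2\delta-2}\dD^{1/2}\lesssim\dD^{1/2}$.

\smallskip\noindent\textit{The noise.} The operator $D\Psi$ is bounded on $H^{1+\theta}$ and on $L^2$. By \eqref{e:gauss} and $\theta+\gamma<1$,
\[
\big(\EE_\eta\|\Upsilon\eta\|^2_{H^{1+\theta}}\big)^{1/2}\lesssim\sum_{N\le\Lambda}N^{1+\theta+\gamma}|U_N|^{1/2}\lesssim\dD^{1/2}.
\]
Finally, $\|\Upsilon\Gamma\|_{L^2\to L^2}\lesssim\sum_NN^{\gamma-1}\lesssim1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:main}]
Apply It\^o's formula to $\|w\|^2=\|\nabla\chi\|^2$, using \eqref{e:chi}. The term $Q(\chi,\chi)$ does not contribute, because $\langle w,w\cdot\nabla w\rangle=0$. By \eqref{e:maxp} and Lemma~\ref{le:errors}, the terms $\rR(\Psi H\chi)$ and $E_1$ contribute at most $C\eps\|\nabla w\|^2$. For small $\eps$ we obtain
\[
\md\|w\|^2\le\big(-\|\nabla w\|^2+C(1+\dD)\big)\,\md t+\md\mart_2,\qquad\md\langle\mart_2\rangle\le C\|\nabla w\|^2\,\md t .
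\]
Set $Y=\|w\|^2+C_1\gG$ and $Z=\|\nabla w\|^2+\dD$, with $C_1\ge1$ large. The first claim follows from Lemma~\ref{le:rough}, \eqref{e:w0} and the Poincar\'e inequality.

For the second claim, take
\[
\chi'=\chi+\sum_N\Delta_N\big(z^N\one_{|z^N|>\ell_N}\big),\qquad y'=\Theta(v)+\sum_N\Delta_N\big(z^N\one_{|z^N|\le\ell_N}\big).
\]
For $t\ge1$ we have $\ell_N\lesssim N^{-\delta_+}$, and $\Theta(v)$ is bounded in $\cC^{2\delta}$. This bounds $y'$. The bounds on $\chi'$ hold because $z^2\lesssim\Phi_\ell(z)$ for $|z|>\ell$.

For the third claim, we repeat the energy estimate in $H^\theta$. We use the product laws
\[
\|w\cdot\nabla w\|_{H^{\theta-1}}\lesssim\|w\|_{H^\theta}\|\nabla w\|,\qquad\|\Psi H\chi\|_{H^\theta}\lesssim\|\Psi\|_{\cC^\delta}\|\nabla w\|_{H^\theta}.
\]
With Lemma~\ref{le:errors}, and for small $\eps$, they give
\[
\md\|w\|_{H^\theta}^2\le C(1+Z)(1+\|w\|_{H^\theta}^2)\,\md t+\md\mart_3
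\]
for a local martingale $\mart_3$. So $(1+\|w\|^2_{H^\theta})\exp(-C\int_0^t(1+Z))$ is a non-negative supermartingale, and its initial value is bounded by \eqref{e:w0}. By \eqref{e:drift}, $\EE\int_0^TZ\le Y_0+CT$. Hence $\sup_{t\le T}\|w\|_{H^\theta}$ is bounded in probability. We conclude with $\|\psi\|_{\cC^\theta}\lesssim\|w\|_{H^\theta}+1$.
\end{proof}

\begin{rmk}\label{rmk:L2}
If $y=0$, then $z^N[0]=0$ and we may take $\ell_N=\eps_NN^{\delta-\delta_+}$. The second claim then holds for all $t\ge0$.
\end{rmk}

\section{Well-posedness and moment bounds}\label{sec:wp}
\subsection{The transformed equation}
After increasing $\gamma$ slightly, we may assume that the truncations of $\phi$ converge to $\phi$ in $\|\cdot\|_\gamma$. From now on we use Proposition~\ref{pr:normal} with $\theta$ in place of $\delta$. By its third claim, $\Theta$, $\nN$, $\eE$ and $\Sigma$ extend by continuity to our $\phi$, with the same bounds. Since $\Theta$ maps $\cC^\theta$ into $\cC^{2\theta}$, the maps $\Psi$ and $\Psi^{-1}$ are also bounded and Lipschitz on bounded subsets of $\cC^{\bar\delta}$ and of $\cC^{\delta_+}$, jointly with $\phi$.

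Let $\phi$ have finite support and let $\psi$ be a smooth solution of \eqref{e:psi}. By It\^o's formula and \eqref{e:normal}, $v=\Psi^{-1}(\psi)$ solves
\begin{equation}\label{e:v}
\md v=(\Delta v+\tilde\nN(v))\,\md t+\Sigma(v)\Gamma\,\md W,\qquad\tilde\nN:=\nN+\Sigma\eE .
\end{equation}
This equation makes sense for general $\phi$. The map $\tilde\nN:\cC^\theta\to\cC^{2\theta-2}$ is bounded and Lipschitz on bounded sets. So is $\lambda^{1-\gamma}\Pi_\lambda\Sigma\Gamma$, as an operator on $L^2$ and uniformly in $\lambda$.

Let $\pi$ be the radial retraction onto the ball of radius $R$ in $\cC^\theta$. The \emph{truncated equation} is \eqref{e:v} with its coefficients evaluated at $\pi v$. We apply Lemma~\ref{le:conv} with $a=\min\{2\theta,1-\gamma\}>\delta_+$. Picard iteration and Gronwall's lemma show that the truncated equation has a unique mild solution. For large $p$, and locally uniformly in $T$, they also give
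\begin{align}
\EE\sup_{t\le T}\|v[t]-v'[t]\|^p_{\cC^{\bar\delta}}&\lesssim_R\|v[0]-v'[0]\|^p_{\cC^{\bar\delta}}+\|\phi-\phi'\|_\gamma^p,\label{e:stab}\\
\EE\sup_{t\le T}\|v[t]-e^{t\Delta}v[0]\|^p_{\cC^{\delta_+}}&\lesssim_RT .\label{e:gain}
\end{align}
Here $v'$ is the solution with coefficients $\phi'$, driven by the same $W$.

\subsection{Proof of the main result}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1: convergence.} Let $\psi^n$ be the stream function of $u^n$. Let $\Psi_n$ be the change of variables for the noise $P_{\le n}\xi$, and put $v^n=\Psi_n^{-1}(\psi^n)$. Then $v^n[0]$ converges in $\cC^{\bar\delta}$.

By the third claim of Proposition~\ref{pr:main}, $\sup_{t\le T}\|v^n\|_{\cC^\theta}<R$ with probability close to $1$ when $R$ is large. This is uniform in $n$ and over bounded sets of data. On this event, $v^n$ coincides with the solution of the truncated equation. By \eqref{e:stab}, $v^n$ converges in probability in $C([0,T];\cC^{\bar\delta})$.

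The limit $v$ is the unique solution of \eqref{e:v}. It is global, and it depends continuously in probability on its initial datum. It is therefore a Feller Markov process. The same is true of $u=\np\Psi(v)=\lim u^n$.

\smallskip\noindent\textit{Step 2: the exponential bound.} By the definition of $V_\alpha$ and the boundedness of $\mathbf P$, we can write $x=\np(\chi_0+y)$, with $\|\nabla\chi_0\|\le V_\alpha(x)+1$ and $\|y\|_{\cC^{\bar\delta}}\lesssim\alpha$. We apply Proposition~\ref{pr:main} to $P_{\le n}\chi_0+P_{\le n}y$.

With $c=1/(2C)$, the bounds \eqref{e:drift} and $Y\le CZ$ give
\[
Y_t\le e^{-ct}Y_0+C/c+\int_0^te^{c(s-t)}\big(\md\mart_s-\tfrac12Z_s\,\md s\big).
\]
For $\rho\le1/C$, the exponential of $\rho$ times the integral has expectation at most $1$, by the bound on $\langle\mart\rangle$. Hence
\[
\EE e^{\rho Y_t}\le\exp\big(\rho e^{-ct}Y_0+\rho C/c\big).
\]
For $t\ge1$, use the decomposition $\psi^n[t]=\chi'+y'$. Since $\delta_+>\bar\delta$, there is a fixed $N_1$ such that $\|\np P_{>N_1}y'\|_{\cC^{-\beta}}\le\alpha$. So $V_\alpha(u^n[t])^2\lesssim Y_t+1$. This proves \eqref{e:main} for $u^n$, and Fatou's lemma gives it for $u$. For $x\in L^2$ and $t\le1$, take $y=0$ and use Remark~\ref{rmk:L2}.

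\smallskip\noindent\textit{Step 3: invariant measures.} We have $H^2\subset\cC^{\delta_+}$ and $\EE\int_0^TZ\le Y_0+CT$. So Proposition~\ref{pr:main} and Fatou's lemma give
\begin{equation}\label{e:average}
\EE\int_1^T\|\psi[t]\|^2_{\cC^{\delta_+}}\,\md t\le C(T+V_\alpha(x)^2).
\end{equation}
Balls of $\cC^{\delta_+}$ are compact in $\cC^{\bar\delta}$. The Krylov--Bogoliubov argument therefore yields an invariant measure.

If $\mu_\star$ is any invariant measure and $R>0$, then
\[
\int\min\{e^{\rho_0V_\alpha^2},R\}\,\md\mu_\star\le\int\min\{\pP_te^{\rho_0V_\alpha^2},R\}\,\md\mu_\star .
\]
Use \eqref{e:main}, and let first $t\to\infty$ and then $R\to\infty$. This gives $\int e^{\rho_0V_\alpha^2}\md\mu_\star\le e^{C\rho_0}$, and the tail bound follows.
\end{proof}

\section{Exponential mixing}\label{sec:mixing}
We now work under the assumptions of Theorem~\ref{thm:mixing}. Put $r_0=1-\gamma_0$, so that $0<r_0<2\bar\delta$, and choose $\theta$ in \eqref{e:exponents} with $r_0<2\theta$. Since $D\Psi$ is bounded on $H^{r_0}$, we have
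\begin{equation}\label{e:CM}
\|\Gamma^{-1}D\Psi(\pi v)h\|\lesssim_R\|h\|_{H^{r_0}} .
\end{equation}
Let $\tilde\pP_t$ be the semigroup of \eqref{e:v}, and let $B_\eps$ be the ball of radius $\eps$ in $\cC^{\bar\delta}$. We normalise the total variation distance to be at most $1$.

\subsection{Continuity in total variation}
\begin{lem}\label{le:TV}
There is $\eps>0$ such that $\|\tilde\pP_1(v_0,\cdot)-\tilde\pP_1(0,\cdot)\|_{TV}\le\frac14$ for all $v_0\in B_\eps$.
\end{lem}
\begin{proof}
Choose $R$ so that solutions started in $B_1$ stay in the ball of radius $R$ of $\cC^\theta$ up to time $1$, with probability at least $15/16$. It then suffices to prove the bound $\frac18$ for the truncated equation.

Let $v$ be its solution started from $0$. Define $v'=v+(1-t)h$, where $h[0]=v_0$ and
\[
\md h=\Delta h\,\md t+\frac{\tilde\nN(\pi v')-\tilde\nN(\pi v)}{1-t}\,\md t+\frac{\Sigma(\pi v')-\Sigma(\pi v)}{1-t}\,\Gamma\,\md W .
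\]
The coefficients vanish at $h=0$ and are Lipschitz in $h\in\cC^\theta$, uniformly in $t<1$. By Proposition~\ref{pr:normal}, the noise coefficient satisfies the assumption of Lemma~\ref{le:conv} with $a=\theta+1-\gamma>2\theta$. Gronwall's lemma then gives
\[
\EE\sup_{t\le1}\|h[t]-e^{t\Delta}v_0\|_{\cC^r}^p\lesssim\|v_0\|_{\cC^\theta}^p\qquad\text{for }r<2\theta\text{ and large }p .
\]
Since $r_0<2\theta<1+\theta$, it follows that $\EE\int_0^1\|h\|_{H^{r_0}}^2\md t\lesssim\|v_0\|^2_{\cC^\theta}$.

The process $v'$ starts from $v_0$ and satisfies $v'[1]=v[1]$. It solves the truncated equation driven by $\md W+g\,\md t$, where $g=-\Gamma^{-1}D\Psi(\pi v')h$. By Girsanov's theorem, Pinsker's inequality and \eqref{e:CM}, the distance in question is at most $(\EE\int_0^1\|g\|^2\md t)^{1/2}\lesssim\|v_0\|_{\cC^\theta}$.
\end{proof}

\subsection{Accessibility}
\begin{lem}\label{le:access}
For all $K,\eps>0$ there are $t_0,c_0>0$ such that $\tilde\pP_{t_0}(v_0,B_\eps)\ge c_0$ whenever $\|v_0\|_{\cC^{\delta_+}}\le K$.
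\end{lem}
\begin{proof}
Choose $N_0=N_0(K,\eps)$ so that $h=P_{\le N_0}v_0$ satisfies $\|v_0-h\|_{\cC^{\bar\delta}}\le\eps/2$. Take $R$ large in terms of $K$, and add the constant drift $-h/t_0$ to the truncated equation. As in \eqref{e:gain}, its solution satisfies
\[
\sup_{t\le t_0}\big\|v[t]-v_0+(t/t_0)h\big\|_{\cC^{\bar\delta}}\to0\qquad\text{as }t_0\to0,
\]
in probability and uniformly in $v_0$. So for small $t_0$, with probability at least $\frac12$, the truncation is never active and $v[t_0]\in B_\eps$.

The added drift amounts to shifting $\md W$ by $-t_0^{-1}\Gamma^{-1}D\Psi(\pi v)h\,\md t$. By \eqref{e:CM}, this shift is bounded in $L^2$ by a deterministic constant. Girsanov's theorem concludes the proof.
\end{proof}

\subsection{Conclusion}
We use Harris' theorem in the following form \cite[Theorem~3.6]{Hai10}. Let $P$ be a Markov kernel, and let $V\ge0$ satisfy $PV\le\frac12V+C_0$. Suppose that $\|P(x,\cdot)-P(x',\cdot)\|_{TV}\le1-c$ for some $c>0$, whenever $V(x),V(x')\le8C_0$. Then $P$ has a unique invariant measure $\mu_\star$, and $\|P^j(x,\cdot)-\mu_\star\|_{TV}\le C(1+V(x))e^{-c'j}$ for some $C,c'>0$.

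\begin{proof}[Proof of Theorem~\ref{thm:mixing}]
By \eqref{e:main} and Jensen's inequality, there is $C_0$ such that $\pP_TV_\alpha\le\frac12V_\alpha+C_0$ for all large $T$.

Let $V_\alpha(x)\le8C_0$. By \eqref{e:average}, there is a time $t\in[1,2]$ at which $\|v[t]\|_{\cC^{\delta_+}}\le K_1$ with probability at least $\frac12$. We restart the process at that time. The uniform non-explosion bound from Section~\ref{sec:wp} and \eqref{e:gain} show that $\|v[3]\|_{\cC^{\delta_+}}\le K_2$ with probability at least $\frac14$. Here $K_1$ and $K_2$ do not depend on $x$.

Take $\eps$ from Lemma~\ref{le:TV}. By Lemma~\ref{le:access}, $v[3+t_0]\in B_\eps$ with probability at least $c_0/4$. Lemma~\ref{le:TV} then gives
\[
\|\pP_T(x,\cdot)-\pP_T(x',\cdot)\|_{TV}\le1-c_0/8
\]
for all $T\ge4+t_0$ and all $x,x'$ with $V_\alpha(x),V_\alpha(x')\le8C_0$. Harris' theorem thus applies to $\pP_T$ for a large $T$. The invariant measure from Theorem~\ref{thm:main} is invariant for $\pP_T$, so it is the unique one. The bound extends to all times because $t\mapsto\|\pP_t(x,\cdot)-\mu_\star\|_{TV}$ is non-increasing.
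\end{proof}

\end{document}
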